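\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bT{\mathbb{T}}
\def\bZ{\mathbb{Z}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\dd{\mathrm{d}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Viscous conservation laws with a convex entropy]{Blow-up and non-uniqueness for viscous conservation laws with a convex entropy}
\author{Claude}
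\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a convex entropy does not make the artificial viscosity approximation of a hyperbolic system of conservation laws globally well posed, even in one space dimension. For every $d\ge1$ and $p>1+2/d$, we construct a symmetric system on $\bR^d$, with a smooth flux of growth at most $p$, for which a solution with smooth compactly supported data becomes unbounded in finite time. The solution has two different continuations, and both satisfy the local entropy identity. The exponent $1+2/d$ is sharp.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem with large data for the system
\begin{equation}\label{main}
u_t+D_j\big(f_j(u)\big)=\Delta u \quad\text{in}\,\,(0,T)\times\bR^d,
\end{equation}
where $u$ takes values in $\bR^m$. This is the simplest parabolic regularization of a system of conservation laws. We assume that the fluxes are gradients, $f_j=\nabla G_j$. The inviscid system is then symmetric hyperbolic and has the convex entropy $|u|^2/2$; see \cite{Go,FL}. Smooth solutions of \eqref{main} satisfy
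\begin{equation}\label{entropy}
\partial_t\frac{|u|^2}2+D_j\big(u\cdot f_j(u)-G_j(u)\big)+|Du|^2=\Delta\frac{|u|^2}2,
\end{equation}
and hence, if they decay at infinity,
\begin{equation}\label{energy}
\|u(t)\|_2^2+2\int_0^t\|Du(s)\|_2^2\,ds=\|u(0)\|_2^2 .
\end{equation}
The first step of the vanishing viscosity method is to solve \eqref{main} globally in time. The question we address is whether the entropy is enough for this step. We prove that the answer is positive for all fluxes with
\[
|\nabla f_j(u)|\lesssim(1+|u|)^{p-1}
\]
if and only if $p\le1+2/d$. Above this exponent both regularity and uniqueness can fail.

The known global results use some further hypothesis. For $m=1$ there is the maximum principle. Chueh, Conley, and Smoller \cite{CCS} obtained a substitute for systems with bounded invariant regions. Hoff and Smoller \cite{HS} used a convex entropy to obtain global solutions for bounded data which are sufficiently small in $L_2$. Bianchini and Bressan \cite{BB} treated strictly hyperbolic systems on the line with data of small total variation. See also \cite{AM} for a class of one-dimensional viscous systems with additional structure. For $p\le1+2/d$, the identity \eqref{energy} is subcritical or critical with respect to scaling, and the classical argument for the two-dimensional Navier--Stokes equations applies.

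In the opposite direction, Jenssen \cite{Je} found inviscid systems on the line whose solutions become unbounded. With viscosity, singularities occur for the complex Burgers equation \cite{PoS}, which is not hyperbolic and does not satisfy \eqref{energy}. The work closest to our question is that of Plech\'a\v c and \v Sver\'ak \cite{PS}. Their model of the Navier--Stokes equations contains \eqref{main} with $m=d$ and $G_j=u_j|u|^2/4$. They proved that radial solutions with compactly supported data stay regular for $d\le4$, and gave numerical evidence of blow-up for $d>4$. Tao \cite{T1} proved blow-up in three dimensions for an averaged Navier--Stokes equation, which satisfies \eqref{energy} but has a non-local nonlinearity. For parabolic systems with nonlinear diffusion, Mooney \cite{Mo} constructed singularities in two dimensions. We know of no earlier example of blow-up for \eqref{main} with a convex entropy on the line, for any growth of the flux.

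Our fluxes are built for the purpose and do not come from a physical model. They are not strictly hyperbolic, and we make no claim that the blow-up is stable under perturbation of the data. We use $11$ equations when $d=1$ and $2d+4$ equations when $d\ge2$. We have not tried to minimize these numbers.

Let us describe the proof. We first construct a function $U$ which is homogeneous under parabolic dilations and smooth away from the origin of space-time, together with fields $Q_j$ such that $U_t+D_jQ_j=\Delta U$. If $U$ is an embedding and the one-forms $Q_j\cdot\dd U$ are exact, then $Q_j=\nabla G_j(U)$ for some functions $G_j$. Choosing the solution first and the nonlinearity afterwards is a familiar strategy; see \cite{Mo}. We follow in particular Tao \cite{T2,T3}, who prescribed the inner products of the derivatives of a solution and then realized them by an embedding.

The main difficulty is the case $d=1$. There $Q$ is determined by $U$, so exactness is a nonlinear differential equation for $U$. We write some of the components of $U$ as $(A\omega)_x$, where $\omega$ is a closed curve on a sphere. The equation then prescribes the curvature of $\omega$, and it can be solved once a Monge--Amp\`ere type expression in $A$ and $|\omega'|$ has the sign of $t$ and vanishes to the right order at $t=0$. This is where $p>3$ is needed (see Lemma \ref{lem sign}). For $d\ge2$, only two integral conditions have to be met.

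The function $U$ has infinite energy. We localize it by the Lyapunov--Perron method, separately before and after the singular time. The idea of deriving non-uniqueness by truncating forward self-similar solutions with a common initial trace is due to Jia and \v Sver\'ak \cite{JS}.

Section \ref{sec main} fixes the notation and states the theorems, and Section \ref{sec aux} collects the tools for the construction. The case $p\le1+2/d$ is treated in Section \ref{sec L2}. In Section \ref{sec one} we build the homogeneous solutions for $d=1$, and in Section \ref{sec proof} we localize them and prove Theorem \ref{thm one}. Section \ref{sec multi} deals with $d\ge2$.

\section{Notation and main results}\label{sec main}

Points of $\bR^{d+1}$ are written $X=(t,x)$. We write $D_j=\partial/\partial x_j$ and sum over repeated indices. The symbol $\nabla$ is the gradient in the state variable $u$, and $\dd$ is the exterior derivative. A dot denotes the Euclidean inner product, and $\|\cdot\|_\ell$ is the norm of $L_\ell(\bR^d)$. We let $C_0$ be the space of continuous functions on $\bR^d$ that tend to zero at infinity, and $C_c^\infty$ the space of smooth functions with compact support. The letter $N$ denotes constants which may change from line to line. We fix a smooth function $\chi:\bR\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $(-2,2)$.

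Set
\[
\cX=\bR^{d+1}\setminus\{0\},\qquad \rho(t,x)=(t^2+|x|^4)^{1/4}.
\]
For $a\in\bR$, let $\cH^a$ be the space of smooth scalar or vector-valued functions $v$ on $\cX$ such that
\[
v(r^2t,rx)=r^av(t,x)\quad\text{for all}\,\,r>0.
\]
They satisfy $|v|\le N\rho^a$ and Euler's identity $2tv_t+x_jD_jv=av$. We denote by $\cR^a$ the subspace of those $v\in\cH^a$ which are smooth functions of $(t,|x|^2)$. Given $p>1$, we put
\[
\beta=\frac1{p-1},\quad\text{so that}\quad p\beta=1+\beta .
\]
The condition $p>1+2/d$ is the same as $\beta<d/2$.

\begin{assumption}[$p$]\label{assum}
There are $G_1,\dots,G_d\in C^\infty(\bR^m)$ and a constant $N$ such that $f_j=\nabla G_j$ and
\[
|\nabla f_j(u)|\le N(1+|u|)^{p-1}\quad\text{for all}\,\,u\in\bR^m .
\]
\end{assumption}

\begin{definition}
An \emph{energy solution} of \eqref{main} on $(0,T)$ with initial value $u_0$ is a function
\[
u\in L_\infty\big((0,T);L_2(\bR^d)\big)\cap L_2\big((0,T);W_2^1(\bR^d)\big)
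\]
such that the $f_j(u)$ are locally integrable on $[0,T)\times\bR^d$ and
\[
\int_0^T\!\!\int_{\bR^d}u\cdot(\varphi_t+\Delta\varphi)+f_j(u)\cdot D_j\varphi\,dx\,dt+\int_{\bR^d}u_0\cdot\varphi(0)\,dx=0
\]
for all $\varphi\in C_c^\infty([0,T)\times\bR^d)$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm one}
Let $d=1$, $p>3$, and $m=11$. There is a flux satisfying Assumption \ref{assum} $(p)$ with the following property. For every $\varepsilon>0$ there exist $u_0\in C_c^\infty(\bR^d)$ with $\|u_0\|_2\le\varepsilon$, times $0<T<T_1$, and two energy solutions $u^+$, $u^-$ of \eqref{main} on $(0,T_1)$ with initial value $u_0$ such that:
\begin{enumerate}
\item $u^\pm$ are smooth in $[0,T_1)\times\bR^d$ except at the point $(T,0)$;
\item $u^+=u^-$ for $t<T$, and $\|u^\pm(t)\|_\infty\to\infty$ as $t\to T$;
\item $u^+(t)\ne u^-(t)$ for every $t\in(T,T_1)$;
\item $u^\pm$ satisfy \eqref{entropy} in the sense of distributions in $(0,T_1)\times\bR^d$.
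\end{enumerate}
\end{theorem}

\begin{remark}
The function $u^\pm(t/\nu,x/\nu)$ solves $u_t+f(u)_x=\nu u_{xx}$ and blows up at time $\nu T$. The supremum and the total variation of its initial value do not depend on $\nu$. Thus these two quantities give no lower bound for the lifespan of the smooth viscous approximations that is uniform in the viscosity.
\end{remark}

\begin{theorem}\label{thm multi}
The conclusions of Theorem \ref{thm one} are also true for $d\ge2$, $p>1+2/d$, and $m=2d+4$.
\end{theorem}

The next theorem shows that the range of $p$ cannot be enlarged. It follows from standard arguments and is included for this reason only.

\begin{theorem}\label{thm global}
Let $d,m\ge1$, and let Assumption \ref{assum} $(p)$ hold with $p\le1+2/d$. For every $u_0\in C_c^\infty(\bR^d)$, the system \eqref{main} has a smooth solution on $[0,\infty)\times\bR^d$ with initial value $u_0$. On each finite time interval it is bounded, and it is the only energy solution with this initial value.
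\end{theorem}

\section{Auxiliary results}\label{sec aux}

In this section $0<\beta<d/2$. It is convenient to allow a small viscosity $\nu>0$, and we write
\[
L=\nu\Delta-\partial_t .
\]

\begin{definition}\label{def adm}
Let $U=(V,W)\in\cH^{-\beta}$ and $Q_j=(Q_j^V,Q_j^W)\in\cH^{-1-\beta}$, $1\le j\le d$, take values in $\bR^{m-2}\times\bR^2$. We call $(U,Q)$ an \emph{admissible pair} if, for some $\nu>0$:
\begin{enumerate}
\item[(i)] $D_jQ_j=LU$ in $\cX$;
\item[(ii)] $Q_j\cdot\dd U=\dd g_j$ for some scalar functions $g_j\in\cH^{-1-2\beta}$;
\item[(iii)] $V$ is an injective immersion of $\cX$;
\item[(iv)] $W=0$ for $t\le0$, $W$ has no zeros for $t>0$, and the $Q_j^W$ vanish outside $\{|x|^2\le2t\}$.
\end{enumerate}
\end{definition}

An admissible pair gives a flux and two solutions.

\begin{lemma}\label{lem flux}
Suppose that an admissible pair exists. Then there are functions $G_j^0\in C^\infty(\bR^m\setminus\{0\})$, positively homogeneous of degree $p+1$, and $U^\pm\in\cH^{-\beta}$ without zeros such that
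\begin{equation}\label{hom eq}
U^\pm_t+D_j\big(f_j^0(U^\pm)\big)=\Delta U^\pm\quad\text{in}\,\,\cX,\qquad f_j^0=\nabla G_j^0 .
\end{equation}
Moreover, $U^+=U^-$ for $t\le0$, and $U^+\ne U^-$ at every point with $t>0$.
\end{lemma}

\begin{proof}
By (iii) and homogeneity, $V$ has no zeros, and $V/|V|$ embeds the compact hypersurface $\{\rho=1\}$ into the unit sphere. A tubular neighborhood of the image gives an open cone $\cO\subset\bR^{m-2}\setminus\{0\}$ containing $V(\cX)$ and a smooth map $\pi:\cO\to\cX$ such that $\pi(V(X))=X$ and
\[
\pi(r^{-\beta}v)=(r^2t,rx)\quad\text{whenever}\quad\pi(v)=(t,x).
\]
For $t>0$ define the symmetric matrices
\[
C_j=\frac{Q_j^W\otimes W+W\otimes Q_j^W}{|W|^2}-\frac{(Q_j^W\cdot W)\,W\otimes W}{|W|^4},
\]
and let $C_j=0$ for $t\le0$. By (iv), $C_j\in\cH^{-1}$ and $C_jW=Q_j^W$. Set
\begin{multline*}
\Gamma_j(X,v,w)=g_j(X)+Q_j^V(X)\cdot\big(v-V(X)\big)\\
+\tfrac12\,w\cdot C_j(X)w-\tfrac12\,W(X)\cdot C_j(X)W(X).
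\end{multline*}
At $(v,w)=(V(X),\pm W(X))$, the differential of $\Gamma_j$ with respect to $X$ is
\[
\dd g_j-Q_j^V\cdot\dd V-Q_j^W\cdot\dd W=0 .
\]
Hence the function $\Gamma_j(\pi(v),v,w)$ has gradient $(Q_j^V,\pm Q_j^W)(X)$ at this point. It is homogeneous of degree $p+1$ on $\cO\times\bR^2$. Multiply it by a smooth cut-off of degree zero which is supported in $\cO\times\bR^2$ and equals $1$ near the ranges of $(V,\pm W)$, and call the result $\sqrt\nu\,G_j^0$. By (i), the functions $U^\pm(t,x)=(V,\pm W)(t,\sqrt\nu x)$ satisfy \eqref{hom eq}.
\end{proof}

The next two lemmas provide the components responsible for (iii) and (iv). We identify $\bR^2$ with $\bC$ and write $|x|^2+it=\rho^2e^{i\tau}$, $|\tau|\le\pi/2$. Let $\kappa=(1+\beta)/2$ if $d=1$ and $\kappa=1/2$ if $d\ge2$. In both cases $0<\kappa<1$. Define
\begin{equation}\label{def E}
\begin{gathered}
a=\rho^{-1-\beta}e^{-i\kappa\tau}\in\cR^{-1-\beta},\qquad b=\Div\big(xt\rho^{-2-\beta}\big)\in\cR^{-\beta},\\
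E=(b,x_1a,\dots,x_da).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem E}
The map $E:\cX\to\bR^{2d+1}$ is an injective immersion. If $d=1$, then $E$ is the $x$-derivative of an element of $\cH^{1-\beta}$.
\end{lemma}

\begin{proof}
We have $\operatorname{Re}a>0$, so $xa=0$ exactly when $x=0$. For $x\ne0$, the vectors $x\operatorname{Re}a$ and $x\operatorname{Im}a$ determine smoothly $x/|x|$, the angle $\tau$, and $|x||a|=\rho^{-\beta}\sqrt{\cos\tau}$. They therefore determine $(t,x)$ smoothly. On the axis $x=0$ we have $b=d\,|t|^{-\beta/2}\operatorname{sgn}t$, which is injective with non-zero $t$-derivative, and $\dd(x_ka)=a\,\dd x_k$. This proves the first assertion. For $d=1$,
\[
xa=x(x^2+it)^{-(1+\beta)/2}=(1-\beta)^{-1}\partial_x(x^2+it)^{(1-\beta)/2},
\]
which proves the second.
\end{proof}

Let $\phi_\pm=|t|^{-\beta/2}\chi(|x|^2/t)$ for $\pm t>0$, and $\phi_\pm=0$ otherwise. Then $\phi_\pm\in\cR^{-\beta}$. We put
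\begin{equation}\label{def bpm}
b_\pm=\Div(x\phi_\pm).
\end{equation}

\begin{lemma}\label{lem W}
For each $\nu>0$ there is an $\bR^2$-valued $\phi\in\cR^{-\beta}$ such that $W=D_j(x_j\phi)$ and $Q_j^W=L(x_j\phi)$ satisfy condition {\rm(iv)} of Definition \ref{def adm}.
\end{lemma}

\begin{proof}
Let $P$ be the heat kernel of $\partial_t-\nu\Delta$, extended by zero for $t\le0$. With $c=(d-\beta)/2>0$, set
\[
\Phi_0(t,x)=\int_0^\infty P(t-s,x)s^c\,ds,\qquad x\ne0 .
\]
This function is smooth, is homogeneous of degree $2-\beta$, and vanishes for $t\le0$. For $t>0$,
\[
\nu\Delta\Phi_0=\partial_t\Phi_0=c\int_0^\infty P(t-s,x)s^{c-1}\,ds>0 .
\]
Let $\Phi=(1-\chi(4|x|^2/t))\Phi_0$ for $t>0$ and $\Phi=0$ for $t\le0$. Then $D_j\Phi=x_j\phi_1$ with $\phi_1\in\cR^{-\beta}$. Take $\phi=(\phi_1,\phi_+)$, so that $W=(\Delta\Phi,b_+)$. The first component of $W$ is positive for $|x|^2\ge t>0$, and the second is positive for $|x|^2\le t$. Both $L\Phi$ and $\phi_+$ vanish outside $\{|x|^2\le2t\}$.
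\end{proof}

In one dimension we shall need closed spherical curves with prescribed first and second derivative lengths. Let $\bT=\bR/\bZ$.

\begin{lemma}\label{lem curve}
Let $\theta\in C^\infty(\bT)$ be equal to $0$ on some arc and to $\pi/2$ on another. Let $K_1,K_2\in C^\infty(\bT)$ satisfy $K_1>(\theta')^2$ and, with $k=(K_1-(\theta')^2)^{1/2}$,
\begin{equation}\label{curve cond}
K_2>(\theta'')^2+(\theta')^4+6(\theta')^2k^2+(k')^2+k^4 .
\end{equation}
Then there is a smooth $\omega:\bT\to\bR^6$ with $|\omega|=1$, $|\omega'|^2=K_1$, and $|\omega''|^2=K_2$.
\end{lemma}

\begin{proof}
Write the difference of the two sides of \eqref{curve cond} as $k^4\varkappa^2$ with $\varkappa>0$ smooth. On $\bT$ with one point removed, the Frenet equations give a curve in the unit sphere of $\bR^3$ with speed $k$ and geodesic curvature $\varkappa$. Let $\omega_1$ be such a curve with the removed point interior to $\{\theta=\pi/2\}$, and $\omega_2$ one with the removed point interior to $\{\theta=0\}$. Both satisfy
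\[
|\omega_i'|=k,\qquad\omega_i\cdot\omega_i''=-k^2,\qquad|\omega_i''|^2=(k')^2+k^4(1+\varkappa^2).
\]
The curve $\omega=(\omega_1\cos\theta,\omega_2\sin\theta)$ is smooth on $\bT$. By the product rule, $|\omega'|^2=(\theta')^2+k^2$ and
\[
|\omega''|^2=(\theta'')^2+(\theta')^4+6(\theta')^2k^2+(k')^2+k^4(1+\varkappa^2)=K_2 .\qedhere
\]
\end{proof}

Finally, we recall the linear part of the Lyapunov--Perron method.

\begin{lemma}\label{lem LP}
Let $S_0$ and $S$ be bounded operators on a Banach space $\cB$ such that $S-S_0$ is compact. For all but countably many $\vartheta$ larger than the spectral radius of $S_0$, the following hold.
\begin{enumerate}
\item There is a closed subspace $\cB^s$ of finite codimension such that $\|S^kZ\|\le N\vartheta^k\|Z\|$ for $Z\in\cB^s$ and $k\ge0$.
\item If $\|Y_k\|\le M\vartheta^k$ for $k\in\bZ$, then $Z_{k+1}=SZ_k+Y_k$ has a solution, depending linearly on $(Y_k)$, with $\|Z_k\|\le NM\vartheta^k$.
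\end{enumerate}
\end{lemma}

\begin{proof}
Beyond the spectral radius of $S_0$, the spectrum of $S$ consists of isolated eigenvalues of finite algebraic multiplicity. Take $\vartheta$ different from their moduli. Let $P^s$ and $P^u$ be the spectral projections for the inside and the outside of the circle of radius $\vartheta$. They are real if $S$ is real. Let $\cB^s=P^s\cB$ and
\[
Z_k=\sum_{i<k}S^{k-1-i}P^sY_i-\sum_{i\ge k}S^{k-1-i}P^uY_i ,
\]
where negative powers of $S$ are taken on $P^u\cB$. The spectral radius formula gives both bounds.
\end{proof}

\section{$L_2$-estimates and proof of Theorem \ref{thm global}}\label{sec L2}

Let $\ell_*=2(d+2)/d$. The Gagliardo--Nirenberg inequality
\[
\|w\|_{\ell_*}\le N\|w\|_2^{2/(d+2)}\|Dw\|_2^{d/(d+2)}
\]
shows that energy solutions belong to $L_{\ell_*}((0,T)\times\bR^d)$. Together with the inequalities of H\"older and Young, it also gives, for every $\varepsilon>0$,
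\begin{equation}\label{GN}
\int_{\bR^d}|v|^{4/d}|w|^2\,dx\le\varepsilon\|Dw\|_2^2+N(\varepsilon)\|v\|_{\ell_*}^{\ell_*}\|w\|_2^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm global}]
We may assume that $p=1+2/d$, $f_j(0)=0$, and $G_j(0)=0$. The contraction principle applied to Duhamel's formula gives a local solution. It is smooth, decays rapidly in $x$, and can be continued as long as it is bounded. Suppose that it exists on $[0,T)$, where $T<\infty$. By \eqref{energy}, the function $\|u(t)\|_{\ell_*}^{\ell_*}$ is integrable on $(0,T)$.

Let $\ell\ge4$ and $w=|u|^{\ell/2}$. Test \eqref{main} with $|u|^{\ell-2}u$ and use $|f_j(u)|\le N(1+|u|^{2/d})|u|$. We obtain
\[
\frac{d}{dt}\|w\|_2^2+N^{-1}\|Dw\|_2^2\le N\int_{\bR^d}\big(1+|u|^{4/d}\big)w^2\,dx .
\]
By \eqref{GN} and Gronwall's inequality, $\|u(t)\|_\ell$ is bounded on $[0,T)$ for every finite $\ell\ge4$. In particular, $f_j(u)$ is bounded in $L_\ell$ for some $\ell>d$. Since $\|D_je^{t\Delta}v\|_\infty\le Nt^{-1/2-d/(2\ell)}\|v\|_\ell$, Duhamel's formula shows that $u$ is bounded on $[0,T)\times\bR^d$. Hence $u$ is global.

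Let $v$ be another energy solution. Then $f_j(v)\in L_2((0,T)\times\bR^d)$, so the equation for $w=u-v$ may be tested with $w$. This yields
\[
\frac{d}{dt}\|w\|_2^2+\|Dw\|_2^2\le N\int_{\bR^d}\big(1+|u|^{4/d}+|v|^{4/d}\big)|w|^2\,dx .
\]
Now \eqref{GN} and Gronwall's inequality give $w=0$.
\end{proof}

\section{Homogeneous solutions: one space dimension}\label{sec one}

Throughout this section $d=1$, $0<\beta<1/2$, and $\alpha=1-\beta$. For a vector-valued $\Psi\in\cH^\alpha$, put
\[
U=\Psi_x,\qquad Q=L\Psi .
\]
Then condition (i) of Definition \ref{def adm} holds. The form $Q\cdot\dd U$ is closed exactly when
\begin{equation}\label{def cE}
\cE[\Psi]:=Q_t\cdot U_x-Q_x\cdot U_t=\cM[\Psi]+\nu\cV[\Psi]
\end{equation}
vanishes, where
\[
\cM[\Psi]=|\Psi_{xt}|^2-\Psi_{xx}\cdot\Psi_{tt},\qquad
\cV[\Psi]=U_{xt}\cdot U_x-U_{xx}\cdot U_t .
\]
This form is homogeneous of degree $-1-2\beta$. If it is closed, Cartan's formula for the vector field $2t\partial_t+x\partial_x$ gives
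\[
(1+2\beta)\,Q\cdot\dd U=\beta\,\dd(Q\cdot U),
\]
which is (ii). So the equation to be solved is $\cE[\Psi]=0$. Note that $\cE$ is additive over the components of $\Psi$.

The quotient of $\cX$ by the parabolic dilations is a circle. We identify it with $\bT$ and let $s:\cX\to\bT$ be the quotient map. Functions on $\bT$ are regarded as elements of $\cH^0$. We use two kinds of local coordinates on $\bT$: $\sigma=t/x^2$ on each of the half-planes $\pm x>0$, and $y=x/\sqrt{-t}$ for $t<0$.

\begin{lemma}\label{lem polar}
Let $A\in\cH^\alpha$ be positive. There are affine differential operators $\cM_A,\cV_A:C^\infty(\bT)\to\cH^{2\alpha-6}$ and a positive $c\in\cH^{2\alpha-12}$ such that, for every smooth curve $\omega$ with $|\omega|=1$,
\begin{equation}\label{polar}
\cM[A\omega]=\cM_A(|\omega'|^2),\qquad\cV[A\omega]=\cV_A(|\omega'|^2)-ct^3|\omega''|^2 .
\end{equation}
If $A=|x|^\alpha\psi(\sigma)$ and $A^2K\,\dd s^2=|x|^{2\alpha}e(\sigma)\,\dd\sigma^2$, then
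\begin{equation}\label{chart sigma}
|x|^{6-2\alpha}\cM_A(K)=(\alpha\beta\psi+2\sigma\psi')\psi''+(1+\beta)^2(\psi')^2+\Lambda e,
\end{equation}
where $\Lambda e=\sigma e'+(1+\beta+2\beta^2)e$. If $A=|t|^{\alpha/2}\psi(y)$ and $A^2K\,\dd s^2=|t|^\alpha e(y)\,\dd y^2$, then at $t=-1$
\begin{equation}\label{chart y}
8\cM_A(K)=(1-\beta^2)(\psi^2)''-\big(y\partial_y+2-4\beta^2\big)\big((\psi')^2+e\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $K_1=|\omega'|^2$ and $K_2=|\omega''|^2$. Both $\cM[A\omega]$ and $\cV[A\omega]$ are linear combinations, with coefficients in $\cH^{2\alpha-6}$, of $1$, $K_1$, $K_2$, and
\begin{gather*}
\omega\cdot\omega'=0,\qquad\omega\cdot\omega''=-K_1,\qquad\omega'\cdot\omega''=\tfrac12K_1',\\
\omega\cdot\omega'''=-\tfrac32K_1',\qquad\omega'\cdot\omega'''=\tfrac12K_1''-K_2,\qquad\omega''\cdot\omega'''=\tfrac12K_2' .
\end{gather*}
The expression $\cM[A\omega]$ contains no third derivatives, and the coefficient of $|\omega''|^2$ in it is $A^2(s_x^2s_t^2-s_x^2s_t^2)=0$. By Euler's identity for $U$ and $U_x$,
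\[
2t\,\cV[A\omega]=\beta\,U\cdot U_{xx}-(1+\beta)|U_x|^2,\qquad U=(A\omega)_x .
\]
Here $\omega''\cdot\omega'''$ does not occur. The coefficients of $\omega'\cdot\omega'''$ and $|\omega''|^2$ are $\beta A^2s_x^4$ and $-(1+\beta)A^2s_x^4$. This proves \eqref{polar} with
\[
c=\tfrac12(1+2\beta)A^2(s_x/t)^4 .
\]
Since $\dd s\ne0$ and $2ts_t+xs_x=0$, the function $s_x/t=-2s_t/x$ is smooth and has no zeros in $\cX$.

For a vector-valued $\Psi=x^\alpha v(\sigma)$ with $x>0$, we have
\begin{gather*}
\Psi_{tt}=x^{\alpha-4}v'',\qquad\Psi_{xt}=-x^{\alpha-3}\big((1+\beta)v'+2\sigma v''\big),\\
\Psi_{xx}=x^{\alpha-2}\big(-\alpha\beta v+(2+4\beta)\sigma v'+4\sigma^2v''\big).
\end{gather*}
Hence
\[
x^{6-2\alpha}\cM[\Psi]=\alpha\beta\,v\cdot v''+2\sigma\,v'\cdot v''+(1+\beta)^2|v'|^2 .
\]
For $v=\psi\omega$ we have $|v'|^2=(\psi')^2+e$ and $v\cdot v''=\psi\psi''-e$, and \eqref{chart sigma} follows. The case $x<0$ is obtained by reflection.

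For $\Psi=|t|^{\alpha/2}v(y)$ at $t=-1$, we have $\Psi_{xx}=v''$ and
\[
2\Psi_{xt}=yv''+\beta v',\qquad4\Psi_{tt}=y^2v''+(1+2\beta)yv'-(1-\beta^2)v .
\]
Thus $8\cM[\Psi]=(1-\beta^2)(|v|^2)''-(y\partial_y+2-4\beta^2)|v'|^2$, which gives \eqref{chart y}. Every positive $K$ is locally of the form $|\omega'|^2$, and both formulas are affine in $K$. So they hold for all $K$.
\end{proof}

In view of \eqref{polar}, the equation $\cE=0$ determines $|\omega''|^2$. For small $\nu$ its value is large and positive, provided that $\cM_A(K_1)/t^3$ is positive. The next lemma arranges this.

\begin{lemma}\label{lem sign}
There are a positive $A\in\cH^\alpha$ and $K^0,\theta\in C^\infty(\bT)$ such that:
\begin{enumerate}
\item $\cM_A(K^0)/t^3$ is smooth and positive in $\cX$;
\item $K^0\ge0$, and $K^0>0$ where $|\sigma|\le1/2$;
\item $\theta=0$ on some arc, $\theta=\pi/2$ on another, and $(\theta')^2\le K^0/2$.
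\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the region $x\ne0$.}
Choose $e_0\in C^\infty(\bR)$ which is positive for $\sigma<1$, vanishes for $\sigma\ge1$, and equals $|\sigma|^{-\beta-3/2}$ for $\sigma\le-1$. Since $\beta<1/2$,
\[
\Lambda e_0=\big(2\beta^2-\tfrac12\big)e_0<0\quad\text{for}\,\,\sigma\le-1 .
\]
We can therefore choose $F\in C^\infty(\bR)$ such that $F=\Lambda e_0$ for $\sigma\le-1$, $F/\sigma^3$ is smooth and positive for $\sigma<3$, $F=0$ for $\sigma\ge3$, and
\[
\int_{-1}^2(F-\Lambda e_0)\,d\sigma>0 .
\]
Let $\zeta$ be the solution of $\frac12\alpha^2\beta\zeta''=F-\Lambda e_0$ which vanishes for $\sigma\le-1$. Then $\zeta''\ge0$ and $\zeta'>0$ for $\sigma\ge2$, and $\zeta$ is affine for $\sigma\ge3$. For small $\varepsilon>0$, the function $Y=1+\varepsilon\zeta$ satisfies $Y>0$ and $Y-\sigma Y'>0$ on $\bR$.

On both half-planes take $\psi=Y^{\alpha/2}$ and $e=\varepsilon e_0$. The right-hand side of \eqref{chart sigma} becomes
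\begin{equation}\label{def M}
M=\frac{\alpha^2}2Y^{\alpha-3}\Big[(\beta Y+\sigma Y')YY''+\frac{1+\beta}2(Y')^2(Y-\sigma Y')\Big]+\Lambda e .
\end{equation}
We see that $M=\varepsilon F<0$ for $\sigma\le-1$, that $M>0$ for $\sigma\ge2$, and that
\[
M=\varepsilon F+O(\varepsilon^2)\quad\text{in}\,\,C^3([-1,2]).
\]
Observe that
\begin{equation}\label{Lambda}
\Lambda\sigma^i=(i+1+\beta+2\beta^2)\sigma^i .
\end{equation}
Hence we may add to $e$ a function $\chi(4\sigma)(c_0+c_1\sigma+c_2\sigma^2)$, with $c_i=O(\varepsilon^2)$, so that $M(0)=M'(0)=M''(0)=0$. After this change, Taylor's formula gives
\[
M/\sigma^3=\varepsilon F/\sigma^3+O(\varepsilon^2)\quad\text{on}\,\,[-1,2].
\]
Fix $\varepsilon$ so small that $M/\sigma^3>0$ on $\bR$ and $e>0$ for $\sigma<1$. This defines $A$ and $K^0$ for $x\ne0$, and (1) and (2) hold there.

\emph{Step 2: the positive $t$-axis.}
For $\sigma\ge3$ we have $K^0=0$ and $Y=a_0+a_1\sigma$ with $a_0,a_1>0$. Thus $A=(a_0x^2+a_1t)^{\alpha/2}$ extends smoothly across the positive $t$-axis. By \eqref{def M},
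\[
\cM_A(K^0)=\tfrac14\alpha^2(1+\beta)a_0a_1^2\,(a_0x^2+a_1t)^{\alpha-3}>0
\]
in this region, including the axis.

\emph{Step 3: the negative $t$-axis.}
The region $\sigma\le-1$ is $0<|y|\le1$, with $\sigma=-y^{-2}$. There
\[
A=|t|^{\alpha/2}|y|^\alpha,\qquad A^2K^0\,\dd s^2=4\varepsilon|t|^\alpha|y|^{-1}\,\dd y^2 .
\]
Let $\mu(y)$ be the convolution of $|y|$ with an even non-negative mollifier supported in $(-1,1)$. Then $\mu>0$, $\mu=|y|$ for $|y|\ge1$, $\mu\le1$ for $|y|\le1$, and $y\mu'\le\mu$. For $0<\delta<1$, replace $|y|$ in the two formulas above by $\mu_\delta(y)=\delta\mu(y/\delta)$. Now $A$ and $K^0$ are smooth in $\cX$, and they have changed only for $|y|\le\delta$. On this interval the terms of \eqref{chart y} containing $\psi=\mu_\delta^\alpha$ are $O(\delta^{2\alpha-2})$, and
\[
\big(y\partial_y+2-4\beta^2\big)\mu_\delta^{-1}\ge(1-4\beta^2)\mu_\delta^{-1}\ge(1-4\beta^2)\delta^{-1}.
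\]
Therefore, at $t=-1$ and for $|y|\le\delta$,
\[
8\cM_A(K^0)\le N\delta^{-2\beta}-4\varepsilon(1-4\beta^2)\delta^{-1}.
\]
Since $2\beta<1$, this is negative for small $\delta$, and (1) is proved.

Finally, let $\theta=\frac\pi2\chi(2y/\delta)$ for $t<0$ and $\theta=0$ elsewhere. For $|y|\le\delta$,
\[
\dd\theta^2\le N\delta^{-2}\,\dd y^2,\qquad K^0\,\dd s^2\ge4\varepsilon\delta^{-1-2\alpha}\,\dd y^2 .
\]
Since $1+2\alpha>2$, assertion (3) holds for small $\delta$.
\end{proof}

\begin{proposition}\label{prop one}
For $d=1$ and $0<\beta<1/2$, there is an admissible pair with $m=11$.
\end{proposition}

\begin{proof}
Take $A$, $K^0$, and $\theta$ from Lemma \ref{lem sign}. For each $\nu>0$, Lemmas \ref{lem E} and \ref{lem W} give an $\bR^5$-valued $\Psi^\nu\in\cH^\alpha$ with $\Psi^\nu_x=(E,W)$ whose last two components are $x\phi$. We measure elements of $\cH^{2\alpha-6}$ by the $C^3$ norm of their restriction to $\{\rho=1\}$. Choose $\eta=\eta(\nu)>0$ so small that $\eta^2\cE[\Psi^\nu]$ has norm at most $\nu$.

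For $h\in\cH^{2\alpha-6}$ let
\[
\cJ h=\big(\partial_t^ih(0,\pm1)\big)_{i=0,1,2}\in\bR^6 .
\]
If $\cJ h=0$, then $h/t^3$ is smooth in $\cX$, and on $\{\rho=1\}$ it is bounded by a constant times the norm of $h$. Let $\cK\subset C^\infty(\bT)$ be the six-dimensional space spanned by the functions $K$ which correspond, as in Lemma \ref{lem polar}, to $e=\chi(4\sigma)\sigma^i$, $i=0,1,2$, on one half-plane and vanish elsewhere. By \eqref{chart sigma} and \eqref{Lambda}, the linear part of $\cJ\cM_A$ is an isomorphism of $\cK$ onto $\bR^6$.

For $K\in\cK$ put
\[
K_1=K^0+\nu+K,\qquad h=\cM_A(K_1)+\nu\cV_A(K_1)+\eta^2\cE[\Psi^\nu].
\]
We have $\cJ\cM_A(K^0)=0$. Hence, for small $\nu$, the linear system $\cJ h=0$ has a solution $K=O(\nu)$. With this choice $h=\cM_A(K^0)+O(\nu)$. The function
\[
K_2=\frac{h}{\nu ct^3}
\]
belongs to $\cH^0$, and $\nu K_2\to\cM_A(K^0)/(ct^3)>0$ uniformly as $\nu\to0$. In particular, $\min K_2\to\infty$.

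By Lemma \ref{lem sign} (2), $|K|\le K^0/2$ for small $\nu$, so that $k^2=K_1-(\theta')^2\ge\nu$. The functions $k^2$ are bounded in $C^2(\bT)$. A positive $v\in C^2(\bT)$ satisfies $(v')^2\le2v\max|v''|$, so $k'$ is bounded too. Thus the right-hand side of \eqref{curve cond} stays bounded as $\nu\to0$. Fix $\nu$ for which \eqref{curve cond} holds, and take $\omega$ from Lemma \ref{lem curve}. By \eqref{def cE} and \eqref{polar},
\[
\cE[A\omega]+\cE[\eta\Psi^\nu]=h-\nu ct^3K_2=0 .
\]
Consequently, the function
\[
U=\big(\eta E,\,(A\omega)_x,\,\eta W\big):\cX\to\bR^3\times\bR^6\times\bR^2
\]
and the corresponding $Q$ satisfy (i) and (ii). Conditions (iii) and (iv) follow from Lemmas \ref{lem E} and \ref{lem W}.
\end{proof}

\section{Proof of Theorem \ref{thm one}}\label{sec proof}

The arguments of this section apply in every dimension. We assume that $0<\beta<d/2$ and that an admissible pair exists, and we take $G_j^0$, $f_j^0$, and $U^\pm$ from Lemma \ref{lem flux}. Since $p>1$, the functions $f_j^0$ extend to $C^1$ functions on $\bR^m$. Our flux is
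\[
f_j=\nabla G_j,\qquad G_j(u)=\big(1-\chi(2|u|)\big)G_j^0(u).
\]
It satisfies Assumption \ref{assum} $(p)$.

For $0<r\le1$ define
\[
v^r(t,x)=r^\beta v(r^2t,rx),\qquad f_j^r(u)=r^{1+\beta}f_j(r^{-\beta}u).
\]
A function $u$ solves \eqref{main} if and only if $u^r$ solves the same system with flux $f_j^r$. We have $f_j^r=f_j^0$ for $|u|\ge r^\beta$, and
\begin{equation}\label{flux bounds}
\begin{gathered}
|\nabla f_j^r(u)|\le N|u|^{p-1},\qquad|\nabla f_j^r(u)-\nabla f_j^0(u)|\le Nr,\\
|f_j^r(u)-f_j^0(u)|\le N\min(r^\beta,|u|)^p .
\end{gathered}
\end{equation}
For $1<\ell<\infty$, let $\cB_\ell=C_0\cap L_\ell(\bR^d)$ with the norm $\max(\|\cdot\|_\infty,\|\cdot\|_\ell)$.

We first study perturbations of $U=U^\pm$ on one dyadic time interval. Let $J=[t_0,t_1]$ be $[-1,-1/4]$ or $[1,4]$. Given $h\in C(J;C_0)$, consider
\begin{equation}\label{pert}
z_t-\Delta z=-D_j\big(f_j^r(U+h+z)-f_j^0(U)\big)\quad\text{on}\,\,J,\qquad z(t_0)=Z,
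\end{equation}
in the sense of Duhamel's formula. We write $F_j=f_j^r(U+h)-f_j^0(U)$ and let $\|F\|$ be the norm of $(F_j)$ in $C(J;\cB_\ell)$.

\begin{lemma}\label{lem step}
There are a constant $N$ and a bounded operator $S_J$ on $\cB_\ell$, with $S_J-e^{(t_1-t_0)\Delta}$ compact, such that the following holds. For every $\varepsilon>0$ there is $\delta>0$ such that, if $r$, $\sup|h|$, $\|F\|$, and $\|Z\|_{\cB_\ell}$ are at most $\delta$, then \eqref{pert} has a solution with
\[
\|z\|_{C(J;\cB_\ell)}\le N\big(\|Z\|_{\cB_\ell}+\|F\|\big),\qquad z(t_1)=S_JZ+R(Z).
\]
Here $\|R(0)\|_{\cB_\ell}\le N\|F\|$, and $R$ has Lipschitz constant at most $\varepsilon$ on the ball of radius $\delta$.
\end{lemma}

\begin{proof}
Let $c_j=\nabla f_j^0(U)$. These matrices are continuous and satisfy $|c_j|\le N(1+|x|)^{-1}$ on $J\times\bR^d$. The expression differentiated in \eqref{pert} is $c_jz+F_j+n_j(z)$, where
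\[
n_j(z)=f_j^r(U+h+z)-f_j^r(U+h)-c_jz .
\]
We have $n_j(0)=0$. By \eqref{flux bounds} and the uniform continuity of $\nabla f_j^0$ on bounded sets,
\[
|n_j(z)-n_j(\tilde z)|\le o(1)|z-\tilde z|\quad\text{as}\,\,r+|h|+|z|+|\tilde z|\to0 .
\]
The operator $D_je^{t\Delta}$ has norm at most $Nt^{-1/2}$ on $\cB_\ell$. Hence the linear problem
\[
z_t-\Delta z=-D_j(c_jz+F_j),\qquad z(t_0)=Z,
\]
is a Volterra equation with an integrable kernel. Its solution depends boundedly on $(Z,F)$. Let $S_JZ$ be the value at $t_1$ of the solution with $F=0$. All the assertions on \eqref{pert} now follow from the contraction principle.

For the compactness, consider the map
\[
z\mapsto\int_{t_0}^{t_1}D_je^{(t_1-t)\Delta}(c_jz)(t)\,dt
\]
from $C(J;\cB_\ell)$ to $\cB_\ell$. It is a limit in norm of maps of the same form in which $c_j$ has compact support in $[t_0,t_1)\times\bR^d$. Each of these sends bounded sets to bounded subsets of the Schwartz space, and so is compact.
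\end{proof}

\begin{proposition}\label{prop local}
Let $d\ge1$ and $0<\beta<d/2$. If there is an admissible pair with values in $\bR^m$, then the conclusions of Theorem \ref{thm one} hold for these $d$ and $m$, with $p=1+1/\beta$.
\end{proposition}

\begin{proof}
Fix $q$ so large that $\gamma_0=d/q$ satisfies
\begin{equation}\label{gamma}
p\gamma_0<\min\Big(\beta,\frac1{(p+1)(d+2)}\Big).
\end{equation}
In particular, $q\beta>d$ and $q/p>d$. For $t\in J$ we have $|U^\pm|\le N(1+|x|)^{-\beta}$, and hence
\begin{equation}\label{min}
\big\|\min(r^\beta,|U^\pm(t)|)\big\|_{\cB_q}\le Nr^{\beta-\gamma_0}.
\end{equation}

\emph{Step 1: before the singular time.}
Here $U=U^+=U^-$, and we look for $u=U+z$. Let $r_k=2^{-k}$ and $Z_k=z^{r_k}(-1)$. The function $z^{r_k}$ has to solve \eqref{pert} on $J=[-1,-1/4]$ with $h=0$ and $r=r_k$, and
\[
Z_{k+1}(x)=2^{-\beta}z^{r_k}(-1/4,x/2).
\]
By Lemma \ref{lem step}, this takes the form
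\begin{equation}\label{recur}
Z_{k+1}=SZ_k+R_k(Z_k)
\end{equation}
in $\cB_q$. The operator $S$ differs by a compact operator from
\[
S_0Z=2^{-\beta}(e^{3\Delta/4}Z)(\cdot/2),
\]
whose norm is at most $2^{\gamma_0-\beta}$. Choose $\gamma\in(\gamma_0,p\gamma_0)$ such that Lemma \ref{lem LP} applies with $\vartheta=2^{\gamma-\beta}<1$. By \eqref{flux bounds} and \eqref{min}, we have $\|F\|\le N\vartheta^k$ at step $k$, and thus $\|R_k(0)\|\le N\vartheta^k$.

Since $C_c^\infty$ is dense in $\cB_q$, the space $\cB^s$ has a finite-dimensional complement $\cB'\subset C_c^\infty$. Let $Z^*\in\cB_q$, let $k_0$ be a positive integer, and suppose that $\|Y_k\|\le M\vartheta^{k-k_0}$ for $k\ge k_0$. Extend $Y_k$ by zero, and let $\tilde Z_k$ be given by Lemma \ref{lem LP} (2). Let $Z^s$ be the projection of $Z^*-\tilde Z_{k_0}$ onto $\cB^s$ along $\cB'$. Then $Z_k=\tilde Z_k+S^{k-k_0}Z^s$ satisfies, for $k\ge k_0$,
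\[
Z_{k+1}=SZ_k+Y_k,\qquad Z_{k_0}\in Z^*+\cB',\qquad\|Z_k\|\le N_0(\|Z^*\|+M)\vartheta^{k-k_0},
\]
with $N_0$ independent of $k_0$.

Take $\delta$ such that, for all large $k$, the map $R_k$ has Lipschitz constant at most $1/(2N_0)$ on the ball of radius $\delta$. Let
\[
Z^*=\big(\chi(|x|/\lambda)-1\big)U(-1),
\]
with $\lambda$ so large that $N_0\|Z^*\|\le\delta/4$. For every sufficiently large $k_0$, inserting $Y_k=R_k(Z_k)$ above defines a contraction on the set of sequences with $\sup_{k\ge k_0}\vartheta^{k_0-k}\|Z_k\|\le\delta$. Its fixed point solves \eqref{recur}.

We have obtained a solution $u=U+z$ of \eqref{main} on $[t_*,0)$, where $t_*=-4^{-k_0}$. The function $u^{r_{k_0}}(-1)$ is the sum of $\chi(|x|/\lambda)U(-1)$ and an element of a fixed bounded subset of $\cB'$. Therefore
\begin{equation}\label{data}
u(t_*)\in C_c^\infty,\qquad\|u(t_*)\|_2\le N2^{-k_0(d/2-\beta)},
\end{equation}
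with $N$ independent of $k_0$. Fix $k_0$ for which this norm is as small as required. From now on constants may depend on $k_0$. Being bounded on compact subintervals of $[t_*,0)$, the solution is smooth there.

Let $H_j=f_j(u)-f_j^0(U)$ for $t_*\le t<0$. By Lemma \ref{lem step}, the $C(J;\cB_q)$ norms of $z^{r_k}$ and of $f_j^{r_k}(U+z^{r_k})-f_j^0(U)$ are at most $Nr_k^{\beta-\gamma}$. Undoing the scaling, we get
\begin{equation}\label{back}
\|z(t)\|_\infty\le N|t|^{-\gamma/2},\qquad\|H_j(t)\|_\ell\le N|t|^{(d/\ell-1-\gamma)/2},\quad\ell=q,\infty .
\end{equation}

\emph{Step 2: after the singular time.}
For $t>t_*$, $t\ne0$, define
\begin{equation}\label{def h}
h(t)=e^{(t-t_*)\Delta}z(t_*)-\int_{t_*}^{\min(t,0)}D_je^{(t-s)\Delta}H_j(s)\,ds .
\end{equation}
Then $h=z$ for $t<0$, and $h$ solves the heat equation for $t>0$. Let $\ell=q$ or $\infty$. Since $0<\gamma-d/\ell<1$, it follows from \eqref{back} that, for $0<t\le1$,
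\begin{equation}\label{h bound}
\|h(t)\|_\ell\le N+N\int_0^\infty(t+s)^{-1/2}s^{(d/\ell-1-\gamma)/2}\,ds\le Nt^{(d/\ell-\gamma)/2}.
\end{equation}
Thus $\|h^r(t)\|_{\cB_q}\le Nr^{\beta-\gamma}$ for $t\in J=[1,4]$ and $r\le1/2$.

For $t>0$ we look for $u^\pm=U^\pm+h+w$, where $w$ depends on the sign. The function $w^r$ has to solve \eqref{pert} on $J$, with $U=U^\pm$ and with $h^r$ in place of $h$. We now work in $\cB_{q/p}$. By \eqref{flux bounds},
\[
|F_j|\le N\big((1+|x|)^{-1}|h^r|+|h^r|^p+\min(r^\beta,|U^\pm|)^p\big).
\]
Using $q/p>d$ and \eqref{min}, we find that $\|F\|\le Nr^{\beta-\gamma}$.

Let $r_k=2^k$ for negative integers $k$, and let $Z_k=w^{r_k}(1)$. Then $Z_{k+1}(x)=2^\beta w^{r_k}(4,2x)$. We again arrive at \eqref{recur}, this time with $S_0Z=2^\beta(e^{3\Delta}Z)(2\,\cdot)$. Since
\[
S_0^nZ=2^{n\beta}\big(e^{(4^n-1)\Delta}Z\big)(2^n\cdot),
\]
the $L_{q/p}$--$L_\infty$ estimate for the heat semigroup gives $\|S_0^n\|\le N2^{n(\beta-p\gamma_0)}$ on $\cB_{q/p}$. Choose $\gamma'\in(\gamma,p\gamma_0)$ such that Lemma \ref{lem LP} applies, for both signs, with $\vartheta=2^{\beta-\gamma'}>1$. Then $\|R_k(0)\|\le N\vartheta^k$.

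Apply Lemma \ref{lem LP} (2) with $Y_k=R_k(Z_k)$ for $k\le-k_1$ and $Y_k=0$ otherwise. For a sufficiently large $M$, and then a sufficiently large $k_1$, this defines a contraction on the set of sequences with $\sup_{k\le-k_1}\vartheta^{-k}\|Z_k\|\le M$. We obtain $w$ on an interval $(0,t^*)$, with
\begin{equation}\label{forw}
\|w(t)\|_\infty\le Nt^{-\gamma'/2},\qquad\|w(t)\|_{q/p}\le Nt^{(p\gamma_0-\gamma')/2}.
\end{equation}
Put $w=0$ for $t<0$. Then $u^\pm=U^\pm+h+w$ on all of $(t_*,t^*)$, and by \eqref{back}, \eqref{h bound}, and \eqref{forw},
\begin{equation}\label{close}
|u^\pm-U^\pm|\le N|t|^{-\gamma'/2}.
\end{equation}
Recall that $\gamma'<\beta$. For each sign of $t$, the norm $\|U^\pm(t)\|_\infty$ is a positive multiple of $|t|^{-\beta/2}$. The same is true of $\|U^+(t)-U^-(t)\|_\infty$ for $t>0$. Hence $\|u^\pm(t)\|_\infty\to\infty$ as $t\to0$, and, after decreasing $t^*$, we have $u^+(t)\ne u^-(t)$ for $0<t<t^*$.

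\emph{Step 3: across the singular time.}
Write $u=u^\pm$ and $U=U^\pm$. By \eqref{gamma} and \eqref{close}, the function $|u|^{p+1}$ is locally integrable. The equation \eqref{hom eq} holds in the sense of distributions across the origin, because cutting off the set $\{\rho<\varepsilon\}$ produces an error $O(\varepsilon^{d-\beta})$. Let $H_j=f_j(u)-f_j^0(U)$ for both signs of $t$. By \eqref{def h}, and since $w(t)\to0$ in $L_{q/p}$ as $t\downarrow0$,
\[
h_t-\Delta h=-D_j(1_{t<0}H_j),\qquad w_t-\Delta w=-D_j(1_{t>0}H_j).
\]
Adding the three equations shows that $u$ solves \eqref{main} in $(t_*,t^*)\times\bR^d$ in the sense of distributions.

Away from the origin, \eqref{gamma} and \eqref{close} show that $u$ and $f_j(u)$ are locally in $L_{2(d+2)}$, uniformly for $|x|\ge1/2$. Since $2(d+2)>d+2$, the interior estimates for the heat equation imply that $u$ is locally H\"older continuous there and bounded for $|x|\ge1$. Repeated use of the Schauder estimates shows that $u$ is smooth away from the origin; see \cite{LSU} for both estimates.

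In particular, \eqref{entropy} holds away from the origin. Test it with $(1-\chi(\rho/\varepsilon))\varphi$, where $\varphi\ge0$ is a test function. By \eqref{close}, the terms in which a derivative falls on the cut-off are bounded by
\[
N\int_{\{\rho<2\varepsilon\}}\big(\varepsilon^{-2}|u|^2+\varepsilon^{-1}|u|^{p+1}\big)\,dX\le N\varepsilon^{d-2\beta},
\]
which tends to zero. Fatou's lemma shows that $Du$ is locally square integrable. Dominated convergence then gives \eqref{entropy} in $(t_*,t^*)\times\bR^d$.

It remains to see that the energy is finite. Let $\zeta\ge0$ be a smooth function on $\bR^d$ which vanishes for $|x|\le1$ and equals $|x|$ for large $|x|$. Let $\varphi=e^{-\varepsilon\zeta}$, $0<\varepsilon<1$. On the support of $D\varphi$, the function $u$ is bounded and $|u\cdot f_j(u)-G_j(u)|\le N|u|^2$. Also $|D\varphi|+|\Delta\varphi|\le N\varepsilon\varphi$. Hence \eqref{entropy} yields, for $t\ne0$,
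\begin{multline*}
\int_{\bR^d}\varphi|u(t)|^2\,dx+2\int_{t_*}^t\!\int_{\bR^d}\varphi|Du|^2\,dx\,ds\\
\le\|u(t_*)\|_2^2+N\varepsilon\int_{t_*}^t\!\int_{\bR^d}\varphi|u|^2\,dx\,ds .
\end{multline*}
Applying Gronwall's inequality and letting $\varepsilon\to0$, we see that $u$ is an energy solution. In view of \eqref{data}, a translation in time gives all the assertions, with $T=-t_*$ and $T_1=t^*-t_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm one}]
Since $p>3$ means that $0<\beta<1/2$, the theorem follows from Propositions \ref{prop one} and \ref{prop local}.
\end{proof}

\section{Homogeneous solutions: higher dimensions, and proof of Theorem \ref{thm multi}}\label{sec multi}

In this section $d\ge2$ and
\begin{equation}\label{range}
d/2-1<\beta<d/2 .
\end{equation}
We regard elements of the spaces $\cR^{\,\cdot}$ as functions of $t$ and $\xi=|x|^2$, and a prime denotes $\partial_\xi$. For such a function $g$,
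\[
D_j(x_jg)=2\xi g'+d\,g .
\]
For $v\in\cH^{-\beta}$ define
\[
I_\pm(v)=\int_{\bR^d}(v\cdot Lv)(\pm1,x)\,dx=-\int_{\bR^d}\big(\nu|Dv|^2+v\cdot v_t\big)(\pm1,x)\,dx .
\]
The integrals converge, and the integration by parts is valid, because $2+2\beta>d$. The function $a$ is the one in \eqref{def E}, regarded as $\bR^2$-valued.

\begin{lemma}\label{lem multi}
Let $\phi\in\cR^{-\beta}$ be vector-valued, and let $v=D_j(x_j\phi)$ and $U=(v,x_1a,\dots,x_da)$. If $I_+(U)=I_-(U)=0$, then there are $Q_j\in\cH^{-1-\beta}$ which satisfy {\rm(i)} and {\rm(ii)} of Definition \ref{def adm} and whose components corresponding to $v$ are $L(x_j\phi)$.
\end{lemma}

\begin{proof}
Write $L(x_j\phi)=x_jP$ and $L(x_ka)=x_kR$, where $P\in\cR^{-2-\beta}$ and $R\in\cR^{-3-\beta}$. Then
\[
F:=U\cdot LU=v\cdot(2\xi P'+d\,P)+\xi\,a\cdot R\in\cR^{-2-2\beta}.
\]
Define $g$ by
\[
pg(t,x)=\int_0^1r^{d-1}F(t,rx)\,dr\quad\text{for}\,\,t\ne0,
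\]
\[
pg(t,x)=-\int_1^\infty r^{d-3-2\beta}F(r^{-2}t,x)\,dr\quad\text{for}\,\,x\ne0 .
\]
The two integrands are equal by homogeneity. Thus the two definitions agree where both apply, because $I_\pm(U)=0$. By \eqref{range}, each formula gives a smooth function. Hence $g\in\cR^{-2-2\beta}$ and
\begin{equation}\label{g eq}
p(2\xi g'+d\,g)=F .
\end{equation}
At $\xi=0$ this says that $pg=P\cdot v$. So $e=(pg-P\cdot v)/\xi$ is smooth, and \eqref{g eq} becomes
\begin{equation}\label{e eq}
2(\xi e)'+d\,e=a\cdot R-2P\cdot v' .
\end{equation}

The map $(t,\xi)\mapsto a$ is a local diffeomorphism. We can therefore define an $\bR^2$-valued $C\in\cR^{-1-\beta}$ by
\begin{equation}\label{def C}
C\cdot\dd a=\dd g-P\cdot\dd v-\tfrac12e\,\dd\xi .
\end{equation}
Evaluating this identity on $2t\partial_t+2\xi\partial_\xi$ gives
\[
(1+\beta)\,C\cdot a=2(1+\beta)g-\beta P\cdot v+\xi e .
\]
Since $P\cdot v=pg-\xi e$, it follows that $C\cdot a=g+\xi e$. Differentiating in $\xi$ and using \eqref{def C} again, we get
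\[
C'\cdot a=(\xi e)'+P\cdot v'+\tfrac12e .
\]
Now set
\[
A=\frac{R-2C'}{d-1},\qquad B=C-\xi A .
\]
By \eqref{e eq} we have $A\cdot a=e$, and hence $B\cdot a=g$.

Let $Q_j$ have the component $x_jP$ corresponding to $v$, and the component $B\delta_{jk}+Ax_jx_k$ corresponding to $x_ka$. Then $D_j(x_jP)=Lv$ and
\[
D_j(B\delta_{jk}+Ax_jx_k)=x_k\big(2C'+(d-1)A\big)=x_kR ,
\]
which is (i). Moreover, by \eqref{def C},
\[
Q_j\cdot\dd U=(B\cdot a)\,\dd x_j+x_j\big(P\cdot\dd v+C\cdot\dd a+\tfrac12(A\cdot a)\,\dd\xi\big)=\dd(x_jg),
\]
which is (ii).
\end{proof}

\begin{proposition}\label{prop multi}
Under \eqref{range}, there is an admissible pair with $m=2d+4$.
\end{proposition}

\begin{proof}
Write $xa=(x_1a,\dots,x_da)$. For $x\ne0$, the $t$-derivative of $|xa|^2=|x|^2\rho^{-2-2\beta}$ has the sign of $-t$. The functions in \eqref{def bpm} satisfy $\|b_\pm(t)\|_2^2=c_\pm|t|^{d/2-\beta}$ for $\pm t>0$, with $c_\pm>0$. Since $\beta<d/2$, we can fix $\nu$ so small that
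\[
I_+(xa)>0>I_-(xa),\qquad I_+(b_+)<0<I_-(b_-).
\]
Take $W$ from Lemma \ref{lem W}, and choose $\eta>0$ so small that
\[
I_+(xa,\eta b,\eta W)>0>I_-(xa,\eta b,\eta W).
\]
The functionals $I_\pm$ are quadratic and additive over components, and $b_\pm$ vanishes for $\pm t\le0$. Hence there are $\lambda_\pm>0$ such that
\[
U=\big(xa,\ \eta b,\ \lambda_+b_++\lambda_-b_-,\ \eta W\big):\cX\to\bR^{2d+4}
\]
satisfies $I_+(U)=I_-(U)=0$. Its last four components have the form required in Lemma \ref{lem multi}, which gives (i) and (ii). Conditions (iii) and (iv) follow from Lemmas \ref{lem E} and \ref{lem W}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm multi}]
Assumption \ref{assum} $(p)$ becomes stronger as $p$ decreases. We may therefore suppose that $p$ is so close to $1+2/d$ that \eqref{range} holds. The theorem then follows from Propositions \ref{prop multi} and \ref{prop local}.
\end{proof}

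\end{document}
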